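\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The mass-critical NLS outside a strictly convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global wellposedness and scattering for the defocusing mass-critical Schr\"odinger equation outside a smooth, compact, strictly convex obstacle, for all $L^2$ data and in every dimension $d\ge2$. The linear input is an inverse Strichartz theorem at $L^2$ regularity for the Dirichlet Laplacian. Concentration along glancing rays leads to an equation with a linear potential in a half-space, which we also solve. No parametrix or dispersive estimate for the exterior problem is used.
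\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the large data theory of the defocusing mass-critical Schr\"odinger equation in an exterior domain. In the whole space the equation reads
\begin{equation}\label{e:free}
i\partial_tu=H_0u+F(u),\qquad H_0=-\tfrac12\Delta,\quad F(u)=|u|^{4/d}u,
\end{equation}
and its local theory in $L^2(\R^d)$ rests on the Strichartz inequality
\begin{equation}\label{e:str}
\|e^{-itH_0}f\|_{L^p(\R\times\R^d)}\lesssim\|f\|_{L^2},\qquad p=\tfrac{2(d+2)}d.
\end{equation}
Dodson \cite{D3,D2} proved that all $L^2$ solutions of \eqref{e:free} are global and scatter. His proof starts from the inverse theorem for \eqref{e:str} \cite{MV,CKe,BV}, according to which a wave with a substantial $L^p$ norm contains a wavepacket. That wavepacket may have any position, scale and velocity, and it is found by spacetime Fourier analysis.

Jao, Killip, and Visan \cite{JKV} set out to free this theory from translation invariance. They proved an $L^2$ inverse Strichartz theorem for potentials of at most quadratic growth on the line, with the large data problem as the stated goal. Jao \cite{Jao} obtained higher-dimensional versions, and Liu \cite{Liu} has recently solved the large data problem for the inverse-square potential when $d\ge3$.

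We consider a hard obstacle $K$ in place of a potential:
\begin{equation}\label{e:nls}
i\partial_tu=-\tfrac12\Delta u+F(u)\ \text{ in }\Omega=\R^d\setminus K,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0\in L^2(\Omega).
\end{equation}
For strictly convex $K$, Ivanovici \cite{Iv} proved the analogue of \eqref{e:str}, which gives local solutions and small data scattering. Large data results in exterior domains have been obtained in the energy space \cite{BGT,PV,IP,BSS}. They culminate in the theorem of Killip, Visan, and Zhang \cite{KVZ} on the energy-critical equation in three dimensions. As far as we know, even global existence for \eqref{e:nls} with general large $L^2$ data was open in every dimension $d\ge 2$.

The difficulty peculiar to $L^2$ is the unbounded velocity of wavepackets. A packet of width $\lambda\ll1$ moving tangentially to $\partial K$ with speed $\lambda^{-3/2}$ is diffracted and interacts with itself on the same time scale $\lambda^2$. This regime does not occur at the energy-critical level. The method of \cite{JKV} does not reach it either, since it starts from the dispersive estimate and from packets that follow smooth bicharacteristics. Indeed, the dispersive estimate is false outside a ball when $d\ge4$ \cite{IL}.

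\subsection{The setup}
Throughout, $d\ge2$ and $K\subset\R^d$ is compact and convex, with $0$ in its interior. Its boundary $\Sigma$ is smooth and has positive definite second fundamental form. We write $H$ for $-\frac12\Delta$ on $\Omega$ with Dirichlet conditions and extend functions on $\Omega$ by zero. A \emph{solution} is a function in $C_tL^2_x$ that lies in $L^p_{t,x}$ on compact time intervals and obeys the Duhamel formula.

\begin{thm}\label{t:main}
For every $u_0\in L^2(\Omega)$, problem \eqref{e:nls} has a unique global solution, and
\[
\|u\|_{L^p(\R\times\Omega)}\le C(K,\|u_0\|_{L^2}).
\]
There are $u_\pm\in L^2(\R^d)$ such that $\|u(t)-e^{-itH_0}u_\pm\|_{L^2(\R^d)}\to0$ as $t\to\pm\infty$.
\end{thm}

Along the way we obtain the counterpart for $H$ of the inverse theorem in \cite{JKV}. Fix a nonzero radial Schwartz function $\psi_0$.

\begin{thm}\label{t:inv}
For all $\eps,A>0$ there is $c>0$ such that $\|f\|_{L^2(\Omega)}\le A$ and $\|e^{-itH}f\|_{L^p(\R\times\Omega)}\ge\eps$ imply
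\[
\sup_{t\in\R,\ \lambda>0,\ x_0,\xi\in\R^d}\bigl|\bigl\la e^{-itH}f,\ \lambda^{-d/2}e^{ix\cdot\xi}\psi_0\bigl(\tfrac{x-x_0}\lambda\bigr)\bigr\ra\bigr|\ge c.
\]
\end{thm}

The glancing packets described above are governed by a new critical equation,
\begin{equation}\label{e:airy}
i\partial_tv=-\tfrac12\Delta v-x_1v+F(v)\ \text{ in }\{x_1>0\},\qquad v|_{x_1=0}=0,
\end{equation}
in which the potential represents centrifugal force. It must be solved first.

\begin{thm}\label{t:airy}
For all $L^2$ data, \eqref{e:airy} has a unique global solution, and $\|v\|_{L^p_{t,x}}\le C(\|v(0)\|_{L^2})$.
\end{thm}

\subsection{Ideas of proof}
We first show that a Dirichlet wave can be continued into the obstacle so that it differs from a free wave by a function of bounded quadratic variation in time. The continuation is an odd reflection, cut off at depth $N^{-2/3}$ for tangential frequency $N$. The errors are controlled by half a normal derivative in that layer, which we gain from a one-dimensional commutator argument. It follows that Dirichlet waves are nearly piecewise free, so the inverse theorem for \eqref{e:str} transfers to them. The use of local smoothing to compare with the free flow goes back to \cite{ST,BGT}, and smoothing estimates in thin layers appear in \cite{Iv07,Blair}.

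Next we argue by minimal mass, as in \cite{Ker,KM,TVZ}. The usual scheme would require us to show that a bubble cannot refocus after reflection. The corresponding statement takes up a large part of \cite{KVZ}. We avoid it by observing that a minimal sequence cannot emit \emph{any} radiation that misses the obstacle. Convexity and a momentum argument show that a scattering bubble always emits some, in at least one direction of time.

What remains is a solution with precompact orbit. We show that it has a derivative in $L^\infty_tL^2_x$, after which a classical Morawetz identity excludes it. For this we use a splitting into incoming and outgoing waves, in the spirit of \cite{KTV}, and apply it to difference quotients. Time increments are also used in \cite{Liu}, to prove long-time Strichartz estimates. Our argument needs no endpoint Strichartz estimate and so covers $d=2$.

Section~\ref{s:prelim} fixes notation and collects facts about the free equation. Sections~\ref{s:compare} and~\ref{s:bubble} contain the linear theory. Compact solutions are constructed in Section~\ref{s:min} and excluded in Section~\ref{s:rigid}, using a lemma whose proof occupies Section~\ref{s:ext}.

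The constants in our theorems come from compactness and are not explicit. We do not treat the focusing equation. One obstruction is that odd reflection across a flat boundary doubles the mass, so the whole-space theorem does not give the expected threshold.

\section{Preliminaries}\label{s:prelim}

We write $x=(x_1,x')$, $D_j=-i\partial_j$, and $\tau_hf(x)=f(x_1+h,x')$. The norms $\|\cdot\|_p$ and $\|\cdot\|_{p'}$ are taken over spacetime and $\|\cdot\|_2$ over space. For a time interval $J$, $L^p(J)$ means $L^p(J\times\R^d)$. Constants may depend on $d$ and $K$.

\subsection{Symmetries and moving obstacles}
Let $\cG$ be the group generated by phase and spatial rotations, spacetime translations, Galilean boosts and dilations. Up to a phase and a rotation, its elements act by
\begin{equation}\label{e:g}
(gw)(t_0+\lambda^2t,\ x_0+\lambda^2t\xi+\lambda x)=\lambda^{-d/2}e^{i(\lambda\xi\cdot x+\lambda^2t|\xi|^2/2)}w(t,x).
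\end{equation}
They are isometries of $L^p(\R^{1+d})$ and preserve \eqref{e:free}. We also write $g$ for the underlying affine map of spacetime.

Because boosts set the obstacle in motion, we regard obstacles as convex subsets $\cO$ of spacetime. We need the empty set, the sets
\[
\cC=\R\times K\qquad\text{and}\qquad\cP_\kappa=\{x_1\le-\tfrac12\kappa t^2\}\quad(\kappa\ge0),
\]
and their images under $\cG$. The Avron--Herbst substitution
\begin{equation}\label{e:AH}
v(t,x)=e^{i\kappa tx_1-i\kappa^2t^3/6}\,u(t,x_1-\tfrac12\kappa t^2,x')
\end{equation}
turns the Dirichlet problem outside $\cP_\kappa$ into that for $-\frac12\Delta-\kappa x_1$ in $\{x_1>0\}$. This operator is the odd part of the self-adjoint operator $-\frac12\Delta-\kappa|x_1|$. We call \eqref{e:AH} \emph{accelerated coordinates}. Thus \eqref{e:airy} is the equation \eqref{e:free} outside $\cP_1$, and each $\cP_\kappa$ with $\kappa>0$ is a dilate of $\cP_1$.

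For each obstacle, $U(t,s)$ denotes the following operator on $L^2(\R^d)$: restrict to the complement of the obstacle at time $s$, solve the linear Dirichlet problem until time $t$, and extend by zero. Then $U(t,s)=U(t,0)U(s,0)^*$.

\subsection{The free equation}
We use three known facts.

(F1) \cite{D3,D2} Every $L^2$ datum gives a global solution $v\in L^p(\R^{1+d})$ of \eqref{e:free}. There are \emph{scattering data} $\psi_\pm$, of the same mass as $v$, with $\|v(t)-e^{-itH_0}\psi_\pm\|_2\to0$ as $t\to\pm\infty$.

(F2) \cite{MV,BV} Let $f_n$ be bounded in $L^2$ and let $\eps>0$. Along a subsequence there are finitely many $w^j\in L^p$ and $g_n^j\in\cG$ with $\limsup_n\|e^{-itH_0}f_n-\sum_jg_n^jw^j\|_p\le\eps$.

(F3) For $\chi\in C_c^\infty(\R^d)$, the local smoothing estimates of \cite{BK} and \cite[\S2]{BGT} hold globally in time:
\begin{equation}\label{e:ls}
\|\chi e^{-itH_0}f\|_{L^2_tH^{1/2}}+\|\chi e^{-itH}f\|_{L^2_tH^{1/2}_D}\lesssim_\chi\|f\|_2,\qquad H_D^{1/2}=[L^2(\Omega),H^1_0(\Omega)]_{1/2}.
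\end{equation}
Plancherel's theorem in $t$ also gives
\begin{equation}\label{e:ls1}
\|1_{|D_1|>N}\,e^{-itH_0}f\|_{L^2(\R\times\{|x_1|\le R\})}\lesssim(R/N)^{1/2}\|f\|_2.
\end{equation}
Given the Strichartz estimate for the flow in question, the Christ--Kiselev lemma \cite{CK} extends these bounds to solutions with forcing in $L^{p'}_{t,x}+L^1_tL^2_x$.

The next lemma says that scattering cannot reverse the motion of all the mass. For smooth solutions it follows from conservation of momentum.

\begin{lma}\label{l:mom}
Let $v\ne0$ solve \eqref{e:free}, with scattering data $\psi_\pm$. Let $|e|=1$ and $c\in\R$. Then for at least one choice of sign, $\hat\psi_\pm$ does not vanish identically on $\{\pm(e\cdot\xi+c)>0\}$.
\end{lma}

\begin{proof}
After a rotation and a boost, $e\cdot\xi+c=\xi_1$. Suppose the claim fails. Put
\[
w_h=\tau_hv-v,\qquad\mu(h)=\|\tau_h\psi_--\psi_-\|_2,\qquad G_h=(|v|^{4/d}+|\tau_hv|^{4/d})|w_h|.
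\]
Since $|(i\partial_t-H_0)w_h|\lesssim G_h$, Strichartz estimates on finitely many intervals where $v$ is small in $L^p$ give $\|w_h\|_p+\|G_h\|_{p'}\lesssim\mu(h)$. Now approximate $|v|^{4/d}$ in $L^{(d+2)/2}$ by a bounded function of compact support. Use \eqref{e:ls1} for $|\xi_1|>N$, and the bound $\|1_{|D_1|\le N}w_h\|_2\lesssim N|h|$ otherwise. The term containing $\tau_hv$ is treated by translating and replacing $h$ by $-h$. For every $\eps>0$ this gives
\begin{equation}\label{e:Gh}
\|G_h\|_{p'}\le\eps\mu(h)+C_\eps|h|.
\end{equation}

For $N\ge1$ let $d\nu=Ne^{-Nh}\,dh$ on $(0,\infty)$, and define
\[
q=\int(e^{ih\xi_1}-1)\,d\nu,\qquad m=\int\sin(h\xi_1)\,d\nu+\sgn(\xi_1)|q|^2=\frac{N\xi_1+\xi_1|\xi_1|}{N^2+\xi_1^2}.
\]
We estimate the total change of $\la m(D)v,v\ra$. Because $\int|\tau_hv|^p\,dx=\int|v|^p\,dx$,
\[
\frac d{dt}\im\la\tau_hv,v\ra=\re\la F(\tau_hv)+F(v),w_h\ra\qquad\text{and}\qquad\int_0^1\re\la F(v+\sigma w_h),w_h\ra\,d\sigma=0.
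\]
So this derivative is $O(\int G_h|w_h|\,dx)$, which controls the first part of $m$. The second part contributes at most
\[
2\int|\la q(D)F(v),\sgn(D_1)q(D)v\ra|\,dt\lesssim\int\|G_h\|_{p'}\,d\nu\int\|w_h\|_p\,d\nu.
\]
Let $S=\int|m||\hat\psi_-|^2\,d\xi$. By our assumption on the supports, the total change is at least $S$ in modulus. Also $\int\mu^2\,d\nu\le2S$. Hence $S\lesssim(\eps S^{1/2}+C_\eps N^{-1})S^{1/2}$, and so $S\lesssim N^{-2}$. Since $N|m|\to|\xi_1|$ as $N\to\infty$, Fatou's lemma gives $\psi_-=0$, a contradiction.
\end{proof}

\section{Comparison with the free flow}\label{s:compare}

In this section and the next, $\cO$ is $\cC$ or $\cP_1$. The following is our basic linear estimate.

\begin{prop}\label{p:V2}
Let $u=U(\cdot,0)f$ with $\|f\|_2\le1$. There are $u^\sharp\in C(\R;L^2(\R^d))$ and $\omega\ge0$ such that $u^\sharp=u$ outside $\cO$, $\|u^\sharp\|_{L^\infty_tL^2_x}+\int_\R\omega\lesssim1$, and
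\[
\|u^\sharp(t)-e^{-i(t-s)H_0}u^\sharp(s)\|_2^2\le\int_s^t\omega\qquad\text{for all }s<t.
\]
\end{prop}

\begin{cor}\label{c:pw}
Let $u$ be as above, and let $\frac2q+\frac dr=\frac d2$ with $2<q\le\infty$.
\begin{enumerate}
\item[(a)] $\|u\|_{L^q_tL^r_x}\lesssim1$.
\item[(b)] For every $k$ there are a partition of $\R$ into $2^k$ intervals $J_j$ and free waves $v_j$ of mass $O(1)$ with $\|u-1_{\cO^c}\sum_j1_{J_j}v_j\|_p\lesssim2^{k(1/p-1/2)}$.
\item[(c)] There are $\psi_\pm$ with $\|u(t)-e^{-itH_0}\psi_\pm\|_2\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
The function $e^{itH_0}u^\sharp(t)$ converges as $t\to\pm\infty$. The mass of a free wave inside $\cO$ tends to zero, so (c) follows.

For the rest we argue as in \cite{CK}. Enlarge $\omega$ so that it is positive, and split $\R$ into $2^k$ intervals with equal integrals of $\omega$. On each, let $u^k$ be the free wave that agrees with $u^\sharp$ at the left endpoint (asymptotically, for the first interval). Then $u^k\to u^\sharp$ in $L^\infty_tL^2_x$. The difference $u^{k+1}-u^k$ consists of $2^k$ pieces of free waves of norm $O(2^{-k/2})$, on disjoint intervals. Its $L^q_tL^r_x$ norm is therefore $O(2^{k(1/q-1/2)})$. Summing gives (a) and (b).
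\end{proof}

For $\cC$, part (a) is Ivanovici's theorem \cite{Iv}. By \cite{CK}, the retarded estimates $L^{p'}_{t,x}\to L^p_{t,x}\cap C_tL^2_x$ follow. These bounds are invariant under $\cG$, and they hold for $\cP_0$ by reflection.

\subsection{A commutator estimate in the normal variable}
Let $Y$ be a Hilbert space and let $\eps>0$. Let $W(x)$, $x\in\R$, be a smooth family of bounded self-adjoint operators on $Y$ such that
\begin{equation}\label{e:W}
-C_1\eps\le W'\le-c_1\eps,\qquad\|W^{(k)}\|\le C_k\eps^{4/3}\quad(k\ge2).
\end{equation}
With $D=-i\partial_x$, we consider two operators on $L^2(\R;Y)$:
\[
\text{(i)}\quad\cH=\tfrac12D^2+W(x),\qquad\qquad\text{(ii)}\quad\cH=\tfrac12D^2+W(|x|)\text{ on odd functions}.
\]

\begin{lma}\label{l:comm}
Let $\eps$ be small in terms of $c_1$ and the $C_k$. In each case there is a scalar self-adjoint operator $A$, depending only on these constants and $\eps$, such that $A$ and $\la x\ra^2[D,A]$ are bounded on $L^2$ and
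\[
\|\la x\ra^{-2}z\|_{H^{1/2}}^2\lesssim\la i[\cH,A]z,z\ra\qquad\text{for $z$ in the domain of }\cH.
\]
\end{lma}

\begin{proof}
It suffices to treat $z\in C_c^\infty$, since $A$ will be bounded. Let
\[
s(x)=\arctan x,\quad m(\xi)=\arctan\xi,\quad M=\tfrac12(sD+Ds),\quad R=\bigl(m(D)/D\bigr)^{1/2},\quad A_0=RMR.
\]
Then $R$ is elliptic of order $-\frac12$, and $A_0$ preserves parity.

We start with the kinetic term. Writing $Rz=y=\la x\ra\phi$ and integrating by parts,
\begin{equation}\label{e:hardy}
\la i[\tfrac12D^2,M]y,y\ra=\int s'|y'|^2-\tfrac14s'''|y|^2=\int|\phi'|^2+\frac{x^2-1}{2(1+x^2)^2}|\phi|^2.
\end{equation}
Note that $\frac{1-x^2}{2(1+x^2)^2}\le\frac1{16x^2}$. For odd $z$, Hardy's inequality therefore shows that \eqref{e:hardy} is at least $\frac34\|\phi'\|^2\gtrsim\|\la x\ra^{-2}y\|_{H^1}^2\sim\|\la x\ra^{-2}z\|_{H^{1/2}}^2$. For general $z$, interpolation gives the lower bound $c\|\la x\ra^{-2}z\|^2_{H^{1/2}}-C\|\la D\ra^{-1}z\|^2$.

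For the potential term, let $S(w)$ be the class of pseudodifferential operators whose symbols obey $|\partial_x^j\partial_\xi^ka|\lesssim w\la\xi\ra^{-k}$. Then $A_0-s\,m(D)\in S(\la x\ra^{-2}\la\xi\ra^{-1})$, which gives the stated boundedness. Let $V=W$ in case (i). In case (ii) let $V=W(\varrho(x))$, where $\varrho$ is smooth, even, and equal to $|x|$ for $|x|\ge1$. Since $m'=\la\xi\ra^{-2}$, the symbol calculus gives
\begin{equation}\label{e:pot}
i[V,A_0]=\la D\ra^{-1}(-sV'+\eps E)\la D\ra^{-1},\qquad E\in S(\eps^{1/3}+\la x\ra^{-2}),
\end{equation}
uniformly in $\eps$. The calculus applies without change to operator-valued $V$ because $A_0$ is scalar.

In case (ii), $-sV'\ge c\eps$ for $|x|\ge1$. So for small $\eps$ the form \eqref{e:pot} is at least $-C\eps\|\la x\ra^{-2}z\|^2$. The remainder $W(|x|)-V$ is $O(\eps)$ and is supported in $[-1,1]$, so its commutator with $A_0$ obeys the same bound. Both are absorbed by the kinetic term, and we take $A=A_0$.

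In case (i), \eqref{e:pot} is at least $-C\eps\la D\ra^{-2}$. The same calculus gives $i[\cH,m(D)]\ge c\eps\la D\ra^{-2}$. We take $A=A_0+C'\eps^{-1}m(D)$ with $C'$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{p:V2}}
All bounds below pass to $L^2$ limits, so we assume that the data are smooth and compactly supported outside the obstacle. We first treat $\cO=\cC$.

\emph{Normal coordinates.} Let $\rho$ be the signed distance to $\Sigma$, positive in $\Omega$. On a collar $|\rho|\le2\rho_0$ use coordinates $(\rho,\sigma)\in\R\times\Sigma$, and write $dx=\mathcal J\,d\rho\,d\sigma$. Then
\[
\mathcal J^{1/2}(-\Delta)\mathcal J^{-1/2}=-\partial_\rho^2+L(\rho),
\]
where $L(\rho)$ is a self-adjoint differential operator of second order on $L^2(\Sigma)$. By strict convexity the parallel hypersurfaces expand in every direction. Hence
\begin{equation}\label{e:convex}
L'(\rho)-C_0\le-c\Lambda^2,\qquad\Lambda=(1-\Delta_\Sigma)^{1/2}.
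\end{equation}
Let $1=\sum_{N\ge1}P_N$ be a smooth dyadic decomposition in $\Lambda$. Let $\Pi_N$ be the spectral projection onto $N/2\le\Lambda\le2N$, so that $\Pi_NP_N=P_N$. For bounded sequences $c_N$, the operators $\sum c_NN^aP_N$ are uniformly pseudodifferential of order $a$. By averaging over signs,
\begin{equation}\label{e:PL}
\sum_NN^{-1}\|[P_N,L]z\|^2\lesssim\|\Lambda^{1/2}z\|^2.
\end{equation}

Let $\chi(\rho)$ be even, supported in $|\rho|<\rho_0$, and equal to $1$ for $|\rho|\le\rho_0/2$. Let $z$ be the odd extension of $\chi\mathcal J^{1/2}u$ in $\rho$. For a free wave $v$ with Schwartz data, let $\zeta=\chi\mathcal J^{1/2}v$. Put $z_N=P_Nz$ and $\delta_N=\eps^{1/3}N^{-2/3}$, and define
\[
\|y\|_N=\delta_N^{-1/2}\|\la x\ra^{-2}y(\delta_Nx)\|_{H^{1/2}_xL^2(\Sigma)},\qquad\cN(z)^2=\|z\|^2_{H^{1/2}(\R\times\Sigma)}+\sum_N\|P_Nz\|_N^2.
\]
We claim that, for a small fixed $\eps$,
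\begin{equation}\label{e:layer}
\int_\R\cN(z(t))^2\,dt\lesssim\|f\|_2^2,\qquad\int_\R\cN(\zeta(t))^2\,dt\lesssim\|v(0)\|_2^2.
\end{equation}

\emph{Proof of \eqref{e:layer}.} The $H^{1/2}$ terms are bounded by \eqref{e:ls}. On the range of $\Pi_N$ let $B_N(\rho)=\frac12\Pi_N(L(\rho)-C_0\rho)\Pi_N$. By \eqref{e:convex}, $B_N'\le-cN^2$, and all derivatives of $B_N$ are $O(N^2)$. Extend $B_N$ from $[-\rho_0,\rho_0]$ to $\R$ keeping these properties. Then
\[
i\partial_tz_N=-\tfrac12\partial_\rho^2z_N+B_N(|\rho|)z_N+f_N+P_Nf^*,\qquad f_N=\tfrac12\Pi_N[P_N,L(|\rho|)]z+\tfrac12C_0|\rho|z_N.
\]
Here $f^*$ comes from $[\partial_\rho^2,\chi]$. It is supported in $\rho_0/2\le|\rho|\le\rho_0$, and \eqref{e:ls} bounds it in $L^2_tH^{-1/2}_\rho L^2(\Sigma)$.

After the rescaling $\rho=\delta_Nx$, $t=\delta_N^2t'$, the potential becomes $W(|x|)$ with $W(x)=\delta_N^2B_N(\delta_Nx)$. This obeys \eqref{e:W} uniformly in $N$. Let $A_N$ be the operator of Lemma~\ref{l:comm}, written in the variable $\rho$. Integrating $\frac d{dt}\la A_Nz_N,z_N\ra$ gives
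\[
\int_{-T}^T\|z_N\|_N^2\,dt\lesssim\|z_N(T)\|^2+\|z_N(-T)\|^2+\int_\R|\la f_N,A_Nz_N\ra|+|\la P_Nf^*,A_Nz_N\ra|\,dt.
\]
Now sum in $N$. By \eqref{e:PL}, the terms with $f_N$ contribute $O(\|z\|^2_{L^2_tH^{1/2}})$. For the terms with $f^*$, let $\tilde\chi$ be a cutoff to its support that vanishes near $\rho=0$. Then
\[
\|\tilde\chi[\partial_\rho,A_N]\|\lesssim\delta_N^{-1}\cdot\delta_N^2\lesssim1.
\]
Thus $\tilde\chi A_N$ is uniformly bounded on $L^2_\rho$ and on $H^1_\rho$, and hence on $H^{1/2}_\rho$. So these terms are summable as well. The proof for $\zeta$ is the same, with $\rho$ in place of $|\rho|$ and case (i) in place of (ii).

\emph{The continuation.} Let $\beta$ be smooth, equal to $1$ on $[-\frac12,\infty)$ and to $0$ on $(-\infty,-1]$. Put $\beta_N=\beta(\rho/\delta_N)$, where we may assume $\delta_1<\rho_0/2$. Define $u^\sharp=u$ in $\Omega$, and
\[
u^\sharp=\mathcal J^{-1/2}\sum_N\beta_Nz_N\quad\text{in }K.
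\]
Almost orthogonality gives $\|u^\sharp(t)\|_2\lesssim\|f\|_2$. The last formula is valid on both sides of $\Sigma$, and $z$ is $H^2$ across $\Sigma$. So $(i\partial_t-H_0)u^\sharp$ has no part concentrated on $\Sigma$. It vanishes in $\Omega$, while in $K$
\[
2\mathcal J^{1/2}(i\partial_t-H_0)u^\sharp=\sum_N[\partial_\rho^2,\beta_N]z_N+\Bigl[\sum_N\beta_NP_N,L(|\rho|)\Bigr]z+\sum_N\beta_N\bigl(L(|\rho|)-L(\rho)\bigr)z_N.
\]
Pair this with $\zeta$. Let $\tilde P_N$ be a sum of adjacent projections with $\tilde P_NP_N=P_N$. By scaling, the first sum contributes $O(\sum\|z_N\|_N\|\tilde P_N\zeta\|_N)$. The second term is a tangential operator of order one, uniformly in $\rho$, and contributes $O(\|z\|_{H^{1/2}}\|\zeta\|_{H^{1/2}})$.

In the third sum $-\delta_N\le\rho\le0$, so $T=L(|\rho|)-L(\rho)$ is $\delta_N$ times an operator of order two. Write $Tz_N=\tilde P_NTz_N+[T,\tilde P_N]z_N$. Since $\delta_NN^2\le\delta_N^{-2}$, the first part contributes $O(\|z_N\|_N\|\tilde P_N\zeta\|_N)$. The second contributes $O(N^{1/3}\|z_N\|\,\|\zeta\|)$, which sums to $O(\|z\|_{H^{1/2}}\|\zeta\|)$. Altogether,
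\[
\Bigl|\frac d{dt}\la u^\sharp(t),v(t)\ra\Bigr|\lesssim\cN(z(t))\,\cN(\zeta(t)).
\]
By \eqref{e:layer}, Cauchy--Schwarz and duality, the proposition holds with $\omega=C\cN(z)^2$.

\emph{The case $\cO=\cP_1$.} Use accelerated coordinates and conjugate away the free evolution in $x'$. After rescaling by $\delta=\eps^{1/3}$, the odd extension $z$ of the Dirichlet wave solves the equation in case (ii), and free waves solve that in case (i). Here $Y=L^2(\R^{d-1})$, $W=-\eps x$, and there is no forcing. Lemma~\ref{l:comm} thus bounds both in $\la x\ra^2L^2_tH^{1/2}$. The continuation $\beta(x)z$ solves the equation in case (i) up to the error $\frac12[\partial_x^2,\beta]z+\eps(x-|x|)\beta z$. This is supported in $[-1,0]$, and we conclude as before.\qed

\section{Locating a bubble}\label{s:bubble}

Call a bounded sequence $w_n$ in $L^p(\R^{1+d})$ \emph{tame} if, for every $\eps>0$, every subsequence has a further subsequence along which
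\begin{equation}\label{e:tame}
\limsup_n\Bigl\|w_n-\sum_{j\le k}g_n^jw^j\Bigr\|_p\le\eps
\end{equation}
for some $k$, some $w^j\in L^p$, and some $g_n^j\in\cG$. Tameness is preserved by sums, by the action of any sequence in $\cG$, and by uniform approximation in $L^p$. It is also preserved by multiplication by $1_{E_n}$ for convex $E_n\subset\R^{1+d}$. Indeed, $1_{E_n}g_nw=g_n(1_{g_n^{-1}E_n}w)$, and indicators of convex sets converge almost everywhere along a subsequence.

\begin{prop}\label{p:tame}
Let $u_n$ solve $i\partial_tu_n=H_0u_n+f_n$ outside $\cO$ on intervals $J_n$, with Dirichlet conditions and $\|u_n\|_{L^\infty_tL^2_x}+\|f_n\|_{p'}\lesssim1$. Then $1_{J_n}u_n$ is tame.
\end{prop}

\begin{proof}
If $f_n=0$, this follows from (F2) and Corollary~\ref{c:pw}(b). In general, split $J_n$ into $k$ intervals on which $\|f_n\|_{p'}\lesssim k^{-1/p'}$. On each, replace $u_n$ by a homogeneous solution. The total error in $L^p$ is $O(k^{1/p-1/p'})$, which tends to zero as $k\to\infty$.
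\end{proof}

\begin{lma}\label{l:tame}
Let $w_n$ be tame.
\begin{enumerate}
\item[(a)] If $w_n\wto w$ in $L^p$, then $w_n\to w$ in $L^1_{\rm loc}$.
\item[(b)] If $\|w_n\|_p\not\to0$, there are $g_n\in\cG$ with $g_n^{-1}w_n\to w\ne0$ in $L^1_{\rm loc}$ along a subsequence.
\end{enumerate}
\end{lma}

\begin{proof}
If $g_n$ converges, then $g_nw$ converges in $L^p$. If $g_n$ leaves every compact set, then $g_nw\to0$ in $L^1_{\rm loc}$, as one checks from \eqref{e:g} for $w\in C_c$. So \eqref{e:tame} makes $w_n$ precompact in $L^1_{\rm loc}$, which proves (a).

If (b) fails, then (a) gives $g_n^{-1}w_n\to0$ in $L^1_{\rm loc}$ for every sequence $g_n$. Hence $|g_n^{-1}w_n|^{p-1}\wto0$ in $L^{p'}$. Along the subsequence in \eqref{e:tame},
\[
\limsup_n\|w_n\|_p^p\le C\eps+\sum_j\limsup_n\iint|w^j|\,|(g_n^j)^{-1}w_n|^{p-1}=C\eps.
\]
Therefore $\|w_n\|_p\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:inv}]
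Suppose the supremum tends to zero along a sequence $f_n$ obeying the hypotheses. By the last two results there are $g_n$ and a time $\tau$ such that a subsequence of $(g_n^{-1}e^{-itH}f_n)(\tau)$ has a nonzero weak limit in $L^2$. This limit is not orthogonal to every modulated translate of $\psi_0$. Undoing $g_n$ gives a contradiction.
\end{proof}

\section{Minimal counterexamples}\label{s:min}

The Strichartz estimates give the usual local theory outside each of our obstacles. Solutions are unique and conserve mass, and small data have finite $L^p$ norm. A maximal solution with finite $L^p$ norm is global and asymptotic to linear solutions. We also have the following \emph{stability} statement, which is proved by subdividing the time interval; compare \cite[\S3]{Clay}. Let $t_0\in J$, $\|\tilde u\|_{L^p(J)}\le A$, and
\begin{equation}\label{e:stab}
\Bigl\|\tilde u-U(t,t_0)f+i\int_{t_0}^tU(t,s)F(\tilde u(s))\,ds\Bigr\|_{L^p(J)}=\eps\le\eps_0(A).
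\end{equation}
Then the solution $u$ with data $U(t_0,t_0)f$ exists on $J$, and $\|u-\tilde u\|_{L^p(J)}\le C(A)\eps$. The constants are the same for all images of the obstacle under $\cG$.

Let $M_c(\cO)>0$ be the supremum of those $M$ for which the maximal solutions of mass at most $M$ are uniformly bounded in $L^p$. Theorem~\ref{t:airy} asserts that $M_c(\cP_1)=\infty$. In view of Corollary~\ref{c:pw}(c), Theorem~\ref{t:main} amounts to $M_c(\cC)=\infty$. We prove these statements in that order. In this section we assume that $M_c=M_c(\cO)$ is finite, and that
\begin{equation}\label{e:hyp}
\text{either}\quad\cO=\cP_1,\qquad\text{or}\quad\cO=\cC\ \text{ and }\ M_c(\cP_1)=\infty.
\end{equation}

\begin{prop}\label{p:compact}
There is a nonzero global solution outside $\cO$, with uniformly bounded $L^p$ norms on unit time intervals, whose orbit is precompact in $L^2$. For $\cO=\cP_1$, precompactness is meant in accelerated coordinates and modulo translations and modulations in $x'$.
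\end{prop}

We deduce this from the following Palais--Smale property.

\begin{lma}\label{l:PS}
Let $u_n$ be maximal solutions with $\limsup\|u_n\|_2^2\le M_c$. Let $J_n$ be intervals with $\|u_n\|_{L^p(J_n)}=1$, such that the $L^p$ norms of $u_n$ before and after $J_n$ both tend to infinity (they may be infinite). Then along a subsequence there are $g_n\in\cG$, with $g_n\cO=\cO$ and time parameter $t_n\in J_n$, such that $(g_n^{-1}u_n)(0)$ converges in $L^2$.
\end{lma}

\begin{proof}[Proof of Proposition~\ref{p:compact}]
Up to rotations and phases, the symmetries of $\cC$ are time translations. Those of $\cP_1$ are, in accelerated coordinates, time translations together with translations and boosts in $x'$.

By the definition of $M_c$, sequences as in the lemma exist. Let $u$ be the maximal solution whose data is the limit. By stability, its $L^p$ norm is infinite both forward and backward in time.

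Given times $s_n$ in its lifespan, apply the lemma with $u_n=u$ and $J_n=[s_n,s_n']$. Let $u'$ be the solution whose data is the new limit. It also has infinite norm backward in time, so $\|u'\|_{L^p([-T,0])}=2$ for some $T$. Stability gives $t_n-s_n\le T$ for large $n$, and $g_n^{-1}u\to u'$ in $C([-T,0];L^2)$. Hence $u(s_n)$ converges along a subsequence, modulo the stated symmetries. Finally, the local theory is uniform on compact sets of data. This gives global existence and the bounds on unit intervals.
\end{proof}

\subsection{Proof of Lemma~\ref{l:PS}}
We pass to subsequences without comment.

\emph{Step 1: The limiting obstacle.} Proposition~\ref{p:tame} and Lemma~\ref{l:tame} give $g_n$ such that $g_n^{-1}(1_{J_n}u_n)$ has a nonzero limit in $L^1_{\rm loc}$. So there are three times $s_1<s_2<s_3$ at which it has nonzero weak limits in $L^2$. Put $\tilde u_n=g_n^{-1}u_n$ and $\cO_n=g_n^{-1}\cO$.

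Let $\rho_n(t,\cdot)$ be the signed distance to the time $t$ slice of $\cO_n$, positive outside, and let $h_n(t)=\rho_n(t,0)$. The function $\rho_n$ is jointly convex in $(t,x)$. Since $\tilde u_n$ vanishes on $\cO_n$, the numbers $h_n(s_j)$ are bounded below. If some $h_n(s_j)$ tends to infinity, shift that $s_j$ to time $0$. Otherwise $h_n$ is bounded on $[s_1,s_3]$ by convexity, and we shift $s_2$ to time $0$. In either event $t_n\in J_n$ and
\[
\tilde u_n(0)\wto f\ne0.
\]
These properties persist if we compose $g_n$ with a convergent sequence of symmetries that fix $\{t=0\}$. We claim that we can thereby arrange one of the following.
\begin{enumerate}
\item[(A)] $\cO_n=\cO$. We put $\cO_\infty=\cO$.
\item[(B)] $\rho_n\to\rho_\infty=x_1+\frac12\kappa t^2$ in $C^2_{\rm loc}$, where $\kappa=0$ if $\cO=\cP_1$. We put $\cO_\infty=\cP_\kappa$.
\item[(C)] $\cO_n=\R\times\lambda_n^{-1}K$ with $\lambda_n\to\infty$. We put $\cO_\infty=\emptyset$.
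\item[(D)] $h_n(0)\to\infty$. We put $\cO_\infty=\emptyset$.
\end{enumerate}

If (D) fails, then $h_n$ is bounded near $0$, and so $h_n'(0)$ is bounded. Let $x_n,\xi_n,\lambda_n$ be the parameters in \eqref{e:g}. For $\cO=\cP_1$ we have $\rho_n=x_1+\frac12\lambda_n^3t^2+c_nt+b_n$, and all three coefficients are bounded. We remove $b_n$ and $c_n$ by a translation and a boost. This leads to (B) if $\lambda_n\to0$ and to (A) otherwise.

For $\cO=\cC$ we have $\rho_n=\lambda_n^{-1}\rho(x_n+\lambda_n^2t\xi_n+\lambda_nx)$. If $\lambda_n\gtrsim1$, then $x_n/\lambda_n$ and $\lambda_n\xi_n$ are bounded and can be removed. This leads to (A) or (C). If $\lambda_n\to0$, a bounded translation and boost put $x_n$ on $\Sigma$ and make $\xi_n$ tangent there. We rotate so that the normal is $e_1$. Strict convexity gives $\rho(x_n+y)\gtrsim\min(|y|^2,|y|)$ for tangent vectors $y$. So the boundedness of $h_n$ forces $\lambda_n^3|\xi_n|^2\lesssim1$. Taylor expansion now gives (B), with $\kappa=\lim\lambda_n^3\,\nabla^2\rho(x_n)(\xi_n,\xi_n)$.

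In cases (B)--(D) we also record supporting half-spaces:
\begin{equation}\label{e:half}
\cO_n\subset\{e_n\cdot x+c_nt+b_n\le0\},\qquad|e_n|=1,\quad e_n\to e,\quad c_n\to c\in[-\infty,\infty],\quad\inf b_n>-\infty.
\end{equation}
In (D), use a tangent plane to $\rho_n$ at the origin, so that $b_n\to\infty$. In (C), use $x_1-1$. In (B), use the tangent plane at $(t_*,0)$. Then $e=e_1$ and $c=\kappa t_*$, and $t_*$ is at our disposal. Let $I=[0,\infty)$ if $c=+\infty$, let $I=(-\infty,0]$ if $c=-\infty$, and let $I=\R$ in all other cases, including (A).

\emph{Step 2: Convergence of propagators.} Let $U_n$ and $U_\infty$ be the propagators outside $\cO_n$ and $\cO_\infty$. We claim that for $\psi\in L^2$, compact intervals $J\subset I$, and $s\in J$,
\begin{equation}\label{e:conv}
U_n(\cdot,s)\psi\to z:=U_\infty(\cdot,s)\psi\qquad\text{in }L^\infty_tL^2_x(J)\cap L^p(J).
\end{equation}
By Corollary~\ref{c:pw}(a) and interpolation, it suffices to consider the first norm. If $\psi$ is supported in the slice of $\cO_\infty$, both sides tend to zero. So we may take $\psi\in C_c^\infty$ with support outside that slice. Let $\chi_R$ be a smooth cutoff to $|x|\lesssim R$.

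In case (D), $\chi_Rz$ vanishes near $\cO_n$ on $J$ for large $n$. It solves the linear equation up to an error $O(R^{-1})$ in $L^\infty_tL^2_x$. Duhamel's formula gives \eqref{e:conv}.

In case (B), use instead $\chi_R\,z(t,x_1+\rho_n-\rho_\infty,x')$, which vanishes on $\partial\cO_n$. In accelerated coordinates $z(t)$ stays in the domain of the generator. Elliptic regularity then shows that $\partial_tz$ and $\nabla^2z$ are continuous in time and locally $L^2$ up to the boundary, and that $\|\nabla z\|_{L^2(|x|\lesssim R)}\lesssim R^{1/2}$. As $n\to\infty$ the error therefore tends to $\frac12[\Delta,\chi_R]z$, which is $O(R^{-1/2})$.

In case (C), take $\psi\in C_c^\infty(\R^d\setminus\{0\})$. Then $U_n(t,s)\psi$ is bounded in $H^1$ and uniformly Lipschitz in $t$ with values in $L^2$. Any weak limit solves the free equation, because $C_c^\infty(\R^d\setminus\{0\})$ is dense in $H^1$ for $d\ge2$. Conservation of mass makes the convergence strong, and equicontinuity makes it uniform.

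We note a consequence. Let $w_n$ be nonlinear solutions outside $\cO_n$ on $J\ni0$, bounded in $L^p(J)$, with $w_n(0)\wto f'$. By tameness, a subsequence converges weakly and almost everywhere to some $w$. Hence $F(w_n)\wto F(w)$ in $L^{p'}$. By \eqref{e:conv} we can pass to the limit in
\[
\la w_n(t),\psi\ra=\la w_n(0),U_n(0,t)\psi\ra-i\int_0^t\la F(w_n(s)),U_n(s,t)\psi\ra\,ds.
\]
So $w$ is the solution outside $\cO_\infty$ with data $f'$, and $w_n(t)\wto w(t)$ for each $t\in J$.

\emph{Step 3: Bounded times.} In case (A) with $\|f\|_2^2=M_c$, the convergence of $\tilde u_n(0)$ is strong and the lemma is proved. We show that all other cases are impossible. In each of them, the solution $v$ outside $\cO_\infty$ with $v(0)=f$ is global and lies in $L^p$. In (A) this follows from the definition of $M_c$. Otherwise it follows from (F1), applied to the odd extension when $\cO_\infty=\cP_0$, or from \eqref{e:hyp}.

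Let $w_n$ be the solution outside $\cO_n$ with data $U_n(0,0)(\tilde u_n(0)-f)$. Its mass is at most $M_c-\|f\|_2^2+o(1)$, so $w_n$ is global and bounded in $L^p$. Fix a compact interval $J\subset I$ containing $0$. By Step 2, $w_n\to0$ almost everywhere on $J$. It follows that
\[
\|F(v+w_n)-F(v)-F(w_n)\|_{L^{p'}(J)}\lesssim\bigl\||v||w_n|^{4/d}+|v|^{4/d}|w_n|\bigr\|_{L^{p'}(J)}\to0.
\]
Also, by \eqref{e:conv} and approximation of $F(v)$ by functions in $L^1_tL^2_x$,
\[
U_n(t,0)f-i\int_0^tU_n(t,s)F(v(s))\,ds\to v\quad\text{in }L^p(J).
\]
Thus $v+w_n$ satisfies \eqref{e:stab} with data $\tilde u_n(0)$ and $\eps\to0$. We conclude that $\tilde u_n$ is bounded in $L^p(J)$. By Step 2 again, $\tilde u_n(t)\wto v(t)$ for $t\in I$.

\emph{Step 4: Radiation.} We claim that, after reversing time if necessary, $[0,\infty)\subset I$ and there is $z\in C_tL^2_x$ of constant mass such that
\begin{equation}\label{e:escape}
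\lim_{t\to\infty}\la v(t),z(t)\ra\ne0,\qquad\lim_{T\to\infty}\limsup_{n\to\infty}\|U_n(\cdot,T)z(T)\|_{L^p([T,\infty))}=0.
\end{equation}
In case (A), let $z$ be the linear solution to which $v$ scatters.

In the other cases take $z=e^{-itH_0}\psi$, with $\hat\psi\in C_c^\infty(\{e\cdot\xi+c>0\})$. For $t\ge0$, \eqref{e:half} remains true if we replace $b_n$ by $\inf b_n$, and $c_n$ by its minimum with a large constant. By nonstationary phase, $z$ and $\nabla z$ decay faster than any power of $t$ in $L^2$ on a unit neighborhood of these half-spaces, uniformly for large $n$. Cutting off $z$ there and applying Duhamel's formula gives the second condition in \eqref{e:escape}.

It remains to choose $\psi$ so that the first condition holds.
\begin{itemize}
\item If $\cO_\infty=\emptyset$ and $c$ is finite, Lemma~\ref{l:mom} provides $\psi$ for at least one direction of time.
\item If $c=\pm\infty$, use the direction in which $I$ is unbounded. There is then no restriction on the support of $\hat\psi$.
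\item If $\cO_\infty=\cP_0$, the scattering data of the odd extension of $v$ is odd and nonzero. So it has a nonzero part with $\xi_1>0$, and $v$ carries that part as $t\to\infty$.
\item If $\cO_\infty=\cP_\kappa$ with $\kappa>0$, then $v$ is asymptotic to a nonzero free wave by Corollary~\ref{c:pw}(c). Choose $\psi$ first, and then take $t_*$ large.
\end{itemize}

Multiply $z$ by a suitable scalar. By \eqref{e:escape} and Step 3, there is then $\eta>0$ such that for all large $T$,
\[
\limsup_n\|\tilde u_n(T)-z(T)\|_2^2\le M_c-\eta.
\]
The solutions outside $\cO_n$ with these data at time $T$ are bounded in $L^p$, independently of $T$. They satisfy \eqref{e:stab} with data $\tilde u_n(T)$ and error $U_n(\cdot,T)z(T)$. If $T$ is large, stability bounds $\tilde u_n$ in $L^p([T,\infty))$. Step 3 bounds it on $[0,T]$. Since $t_n\in J_n$, this contradicts the divergence of the norm after $J_n$.\qed

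\section{Excluding compact solutions}\label{s:rigid}

To prove Theorems~\ref{t:airy} and~\ref{t:main}, it remains to show that the solutions in Proposition~\ref{p:compact} do not exist. Fix a smooth $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,5]$ and $\theta(6+\xi)+\theta(6-\xi)=1$. The next lemma says that two solutions that emit no radiation have almost the same outgoing part far from the obstacle. It is proved in Section~\ref{s:ext}.

\begin{lma}\label{l:ext}
For every $\eps>0$ there are $\eta>0$ and $R<\infty$ with the following property. Let $u_1,u_2\in C_tL^2_x$ lie in $L^p$ on bounded time intervals and solve \eqref{e:free} in the region $t>0$, $x_1>0$. Suppose that
\[
\sup_{t\ge0}\|u_j(t)\|_{L^2(x_1>0)}\le\eta\qquad\text{and}\qquad\lim_{t\to\infty}\|u_j(t)\|_{L^2(x_1>t)}=0.
\]
Then $w=1_{x_1>0}(u_1-u_2)$ satisfies
\[
\|\theta(D_1)w(0)\|_{L^2(x_1>R)}\le\eps\sup_{t\ge0}\|w(t)\|_2.
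\]
\end{lma}

\subsection{Proof of Theorem~\ref{t:airy}}
Suppose that $M_c(\cP_1)<\infty$. Let $v$ be the solution of \eqref{e:airy} given by Proposition~\ref{p:compact}, extended to be odd in $x_1$. Compactness gives
\[
m(R):=\sup_t\|v(t)\|_{L^2(x_1>R)}\to0\quad\text{as }R\to\infty.
\]

\emph{Decay.} Fix $t_0$ and undo \eqref{e:AH} for $v(t_0+\cdot)$. This gives a solution $u$ of \eqref{e:free} in $\{x_1+t^2/2>0\}$. On the moving half-space $\{x_1>R_0-6t\}$ we have $x_1+t^2/2\ge R_0-18$, and this quantity tends to infinity uniformly as $t\to\infty$. A boost makes the half-space stationary and shifts $\xi_1$ by $6$.

So for large $R_0$ we can apply Lemma~\ref{l:ext} with $\eps=\frac18$ to $u_1=u$, and either $u_2=0$ or $u_2=\tau_hu$ with $|h|\le1$. It controls the part of $u_1-u_2$ selected by $\theta(6+D_1)$. Time reversal controls the part selected by $\theta(6-D_1)$. Adding the two,
\begin{equation}\label{e:two}
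\|(u_1-u_2)(0)\|_{L^2(x_1>R_0+R)}\le\tfrac14\sup_t\|(u_1-u_2)(t)\|_{L^2(x_1>R_0-6|t|)}.
\end{equation}
With $u_2=0$ this gives $m(R_0+R)\le\frac14m(R_0-18)$. Hence $m(R_0)\lesssim e^{-cR_0}$.

Now put $w=\tau_hv-v$ and $\mu=\sup_t\|w(t)\|_2$. Let $m_h$ be defined like $m$, with $w$ in place of $v$. In accelerated coordinates $\tau_hu$ corresponds to $e^{-ith}\tau_hv$. The phase costs at most $|ht|\,m(R_0-6|t|+t^2/2-1)$, so \eqref{e:two} gives
\[
m_h(R_0+R)\le\tfrac14m_h(R_0-18)+C|h|e^{-cR_0}.
\]
Iterating this, and using oddness for $x_1<0$, we obtain
\begin{equation}\label{e:decay}
\|\la x_1\ra w\|_{L^\infty_tL^2_x}\lesssim\mu+|h|.
\end{equation}

\emph{Regularity.} On all of $\R^d$ we have $(i\partial_t-H_0)w=f_1+f_2$. The term $f_1$ comes from the potential, and $\|f_1\|_{L^\infty_tL^2_x}\lesssim\mu+|h|$ by \eqref{e:decay}. The other obeys $|f_2|\lesssim(|v|^{4/d}+|\tau_hv|^{4/d})|w|$. Let $J$ be an interval of length $\delta\le1$. Strichartz estimates on a bounded number of subintervals give
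\begin{equation}\label{e:loc}
\|w\|_{L^\infty_tL^2_x(J)}+\|w\|_{L^p(J)}+\|f_2\|_{L^{p'}(J)}\lesssim\inf_{s\in J}\|w(s)\|_2+\delta(\mu+|h|).
\end{equation}
Use \eqref{e:decay} for $|x_1|>R$, and \eqref{e:ls1} for $|x_1|\le R$ and $|\xi_1|>N$. Together with the trivial bound for $|\xi_1|\le N$, they give
\[
\inf_{s\in J}\|w(s)\|_2\le\delta^{-1/2}\|w\|_{L^2(J\times\R^d)}\lesssim\Bigl(\frac1R+\sqrt{\frac R{\delta N}}\,\Bigr)(\mu+|h|)+N|h|.
\]
Insert this into \eqref{e:loc} and take the supremum over $J$. Choosing $\delta$ small, then $R$ large, then $N$ large, we find $\mu\lesssim|h|$. Thus $\partial_1v\in L^\infty_tL^2_x$. By \eqref{e:loc}, $\partial_1v$ also lies in $L^p$ on bounded time intervals.

\emph{Monotonicity.} Let $s=\arctan x_1$. The momentum identity in the $x_1$ direction reads
\[
\frac d{dt}\int s\im(\bar v\,\partial_1v)=\int s'|\partial_1v|^2-\tfrac14s'''|v|^2+\tfrac2{d+2}s'|v|^p+|s||v|^2.
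\]
It is justified by mollification, given the regularity and decay just proved. The first two terms on the right have a nonnegative sum, by \eqref{e:hardy} for odd functions. The last is bounded below by a positive constant, by compactness. But $\int s\im(\bar v\,\partial_1v)$ is bounded in time. This contradiction proves the theorem.\qed

\subsection{Proof of Theorem~\ref{t:main}}
Suppose that $M_c(\cC)<\infty$. By Theorem~\ref{t:airy}, hypothesis \eqref{e:hyp} holds. So there is a nonzero global solution $u$ of \eqref{e:nls} with precompact orbit. For $0<h<1$ put
\[
w(t)=u(t+h)-u(t),\qquad\mu=\sup_t\|w(t)\|_2.
\]
Then $|(i\partial_t-H)w|\lesssim(|u(t)|^{4/d}+|u(t+h)|^{4/d})|w|$. On a unit time interval $J$, the Strichartz estimates, \eqref{e:ls}, and the equation for $u$ give
\begin{equation}\label{e:three}
\|w\|_{L^\infty_tL^2_x(J)}\lesssim\int_J\|w\|_2\,dt,\qquad\|\chi w\|_{L^2_tH^{1/2}(J)}\lesssim_\chi\mu,\qquad\int_J\|w\|_{H^{-2}(\Omega)}\,dt\lesssim h
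\end{equation}
for $\chi\in C_c^\infty(\R^d)$. We claim that for every $\eps>0$,
\begin{equation}\label{e:absorb}
\int_J\|w\|_2\,dt\le C\eps\mu+C_\eps h.
\end{equation}

Fix orthonormal coordinates. Let $Q_j=1-\theta(D_j)-\theta(-D_j)$ and $Q=Q_1\cdots Q_d$. By compactness, Lemma~\ref{l:ext} applies to $u(t_0+h+\cdot)$ and $u(t_0+\cdot)$ in $\{x_j>R_0\}$ for large $R_0$, in both directions of time. The kernel of $\theta(D_j)$ decays rapidly away from the origin, so the sharp cutoff in that lemma can be removed. For large $R$ we obtain
\[
\|(1-Q_j)w(t)\|_{L^2(x_j>R)}\le\eps\mu.
\]
For $i\ne j$, the operator $Q_i$ is a contraction that commutes with $1_{x_j>R}$. Hence $(1-Q)w$ has norm at most $d\eps\mu$ on the orthant $E=\{\min_jx_j>R\}$.

The operator $Q$ is convolution with a Schwartz function. Let $\chi_0\in C_c^\infty$ equal $1$ near $K$. Then $\|Q\chi_0w\|_{L^2(E)}\le\eps\mu$ for large $R$, while $\|Q(1-\chi_0)w\|_2\lesssim\|w\|_{H^{-2}(\Omega)}$. This proves \eqref{e:absorb} on $E$.

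A fixed number of such orthants, for different choices of coordinates, cover the complement of a ball $B$. On $B\cap\Omega$ the embedding of $H^{1/2}$ in $L^2$ is compact. So for every $\eps'>0$,
\[
\|w\|_{L^2(B\cap\Omega)}\le\eps'\|w\|_{H^{1/2}(B\cap\Omega)}+C_{\eps'}\|w\|_{H^{-2}(\Omega)}.
\]
With \eqref{e:three}, this completes the proof of \eqref{e:absorb}.

By \eqref{e:three} and \eqref{e:absorb}, $\mu\lesssim h$. Thus $Hu+F(u)=i\partial_tu$ is bounded in $L^2$. For almost every $t$ we have $F(u)\in L^{p'}\subset H^{-1}$, and so $u\in H^1_0(\Omega)$. Pairing the equation with $u$ bounds $u$ in $L^\infty_tH^1_0$. Since the nonlinearity is energy-subcritical, elliptic regularity then bounds $u$ in $L^\infty_tH^2$.

This justifies the Morawetz identity with the convex weight $a=(R^2+|x|^2)^{1/2}$. Let $n$ be the outer normal of $K$. Then
\begin{align*}
\frac d{dt}\int_\Omega\nabla a\cdot\im(\bar u\nabla u)&=\int_\Omega\nabla^2a(\nabla u,\nabla\bar u)+\tfrac2{d+2}\Delta a\,|u|^p-\tfrac14\Delta^2a\,|u|^2+\tfrac12\int_\Sigma(n\cdot\nabla a)|\partial_nu|^2\\
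&\ge\frac cR\int_{|x|\le R}|u|^p-\frac C{R^3}\|u\|_2^2,
\end{align*}
where we used $n\cdot x\ge0$ on $\Sigma$. By compactness and H\"older's inequality, $\int_{|x|\le R}|u|^p$ is bounded below, uniformly in $t$ and in large $R$. So for large $R$ the right side exceeds a positive constant. The quantity being differentiated is bounded in time, and we have reached a contradiction.\qed

\section{Proof of Lemma~\ref{l:ext}}\label{s:ext}

Let $\Gamma_a=\{t\ge0,\ x_1>a(1+t)\}$. For a time interval $J$, let $\Gamma_a^J$ be the part of $\Gamma_a$ over $J$. The proof rests on a linear estimate with no boundary condition.

\emph{The linear estimate.} Let $1\le a<b\le4$ and $\gamma=b-a\le1$. Let $J\subset[0,\infty)$ be compact. Suppose that $(i\partial_t-H_0)z=f$ in $\{x_1>0\}$, and that $\|z(t)\|_{L^2(x_1>0)}\le\mu$ on $J$. We claim that, for some absolute $k$,
\begin{equation}\label{e:lin}
\|z\|_{L^p(\Gamma_b^J)}\lesssim\mu+\|f\|_{L^{p'}(\Gamma_a^J)}+\gamma^{-k}\mu\int_J\la s\ra^{-2}\,ds.
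\end{equation}

Let $\zeta(t,x_1)$ be a smooth cutoff that increases from $0$ to $1$ across the strip $a\le x_1/(1+t)\le a+\gamma/4$. Then
\[
(i\partial_t-H_0)(\zeta z)=\zeta f+G_0+\partial_1G_1,
\]
where the $G_j$ are supported in the strip and $\|G_j(t)\|_2\lesssim\gamma^{-2}\mu$. Write $1=\theta_+(D_1)+\theta_-(D_1)$, with $\theta_+$ supported in $\xi_1\ge a+\gamma/2$ and $\theta_-$ in $\xi_1\le a+3\gamma/4$. These multipliers are bounded on $L^2$ and $L^{p'}$, uniformly in $\gamma$.

Represent $\theta_+(D_1)\zeta z$ by Duhamel's formula from the right endpoint of $J$, and $\theta_-(D_1)\zeta z$ by Duhamel's formula from the left endpoint. By the free Strichartz estimates, the data and $\zeta f$ contribute the first two terms in \eqref{e:lin}.

The contribution of the $G_j$ involves the kernels
\[
\int_\R e^{i(x_1-y)\xi-i(t-s)\xi^2/2}\,\xi^j\,\theta_\pm(\xi)\,d\xi,\qquad\pm(s-t)\ge0,\quad j=0,1,
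\]
where $(t,x)\in\Gamma_b$ and $y$ lies in the strip at time $s$. On the support of $\theta_\pm$, the derivative of the phase satisfies
\[
x_1-y-(t-s)\xi\gtrsim\gamma\,(1+t+s+x_1+|t-s||\xi|).
\]
Repeated integration by parts therefore bounds the kernels by
\begin{equation}\label{e:ker}
C\gamma^{-k'}(1+t+s+x_1)^{-10}.
\end{equation}
The remaining factor of the propagator is the free flow in $x'\in\R^{d-1}$. It maps $L^2_{x'}$ into $L^q_tL^p_{x'}$ with $q=\frac{2(d+2)}{d-1}>p$. Minkowski's inequality in $(s,y)$ and H\"older's inequality in $t$ now yield the last term in \eqref{e:lin}.

\emph{The solutions are small in $\Gamma_2$.} Let $u$ be $u_1$ or $u_2$. Fix $T<\infty$ and put $S(a)=\|u\|^p_{L^p(\Gamma_a^{[0,T]})}$, so that $S(1)<\infty$. Split $[0,T]$ into at most $1+\eta^{-p/2}S(a)$ intervals $J$ with $\|u\|_{L^p(\Gamma_a^J)}\le\eta^{1/2}$. Apply \eqref{e:lin} on each, with $\mu=\eta$ and $f=F(u)$. Summing the $p$th powers,
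\[
S(b)\le C(\eta^{1/2}+\eta^{2/d})^pS(a)+C\gamma^{-kp}\eta^{p/2}.
\]
Iterate this along $a_j=1+2^{-j}$. For small $\eta$ the resulting series converges, and $S(2)\lesssim\eta^{p/2}$ uniformly in $T$. Thus $\|u_j\|_{L^p(\Gamma_2)}\lesssim\eta^{1/2}$.

\emph{The difference.} Let $\mu=\sup_t\|w(t)\|_2$. In $\{x_1>0\}$, the function $w$ solves the free equation with forcing $f=F(u_1)-F(u_2)$. For $2\le a<b\le3$ and $J=[0,T]$, H\"older's inequality and \eqref{e:lin} give
\[
\|w\|_{L^p(\Gamma_b^J)}\le C\eta^{2/d}\|w\|_{L^p(\Gamma_a^J)}+C\gamma^{-k}\mu.
\]
The same iteration shows that $\|w\|_{L^p(\Gamma_3)}\lesssim\mu$. Hence $\|f\|_{L^{p'}(\Gamma_3)}\lesssim\eta^{2/d}\mu$.

Finally, take $\zeta$ and the $G_j$ as above, with $z=w$, $a=3$ and $b=4$. Then
\[
\theta(D_1)\zeta w(0)=e^{iTH_0}\theta(D_1)\zeta w(T)+i\int_0^Te^{isH_0}\theta(D_1)(\zeta f+G_0+\partial_1G_1)(s)\,ds.
\]
The first term tends to zero in $L^2$ as $T\to\infty$, by hypothesis. The contribution of $\zeta f$ is $O(\eta^{2/d}\mu)$ in $L^2$. The bound \eqref{e:ker} applies with $\theta$ in place of $\theta_+$, so the $G_j$ contribute $O(R^{-1}\mu)$ in $L^2(x_1>R)$. The same bound holds for $\theta(D_1)(1-\zeta)w(0)$, because $(1-\zeta)w(0)$ is supported in $0\le x_1\le4$. Choosing $\eta$ small and $R$ large completes the proof.\qed

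\end{document}
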